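\documentclass[10pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\qed}{\hfill\rule{1.5mm}{1.5mm}\medskip}
\newcommand{\proof}{\noindent\textit{Proof. }}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Res}{\mathrm{Res}\,}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\res}{\mathrm{res}\,}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{center}
{\LARGE\textbf{Regular approximation of maps from spheres into homogeneous spaces of nonzero Euler characteristic}\par}
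\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every smooth map from a sphere into a homogeneous space of a linear real algebraic group can be approximated by regular maps, provided the target has nonzero Euler characteristic. This establishes a conjecture of Bochnak and Kucharz for all such targets, including those of exceptional type. We also prove that regular maps from a sphere, or from a real, complex, quaternionic or octonionic projective space, are dense among smooth maps into any real flag manifold.\vspace*{1mm}\\
\textbf{Keywords: } real algebraic variety, regular map, homogeneous space, Real cobordism, approximation.\vspace*{1mm}\\
\textbf{MSC: } 14P05, 14P25, 14M17, 55N22
\end{abstract}

\section{Introduction}

A basic question of real algebraic geometry is which continuous maps between real algebraic varieties are limits of regular maps. (We use the terminology of \cite{BCR}.)

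General approximation theorems have mostly been obtained by allowing the approximating maps to be singular. Bilski \cite{Bi} showed that maps from compact sets into spheres are limits of piecewise-regular maps of class $\mathcal{C}^k$. Bilski and Kucharz \cite{BiKu} extended this to uniformly rational targets, and regulous maps into such targets are treated in \cite{Ku}.

For regular maps there are obstructions, but one expects none when the source is a sphere and the target is homogeneous. Here a \textit{homogeneous space} is a real algebraic variety $Y$ with a transitive regular action of a linear real algebraic group. Bochnak and Kucharz proved that a $\mathcal{C}^\infty$ map from a nonsingular variety into $Y$ is a $\mathcal{C}^\infty$ limit of regular maps as soon as it is homotopic to a regular map (\cite{BK22}, Theorem 1.1). They conjectured that regular maps are dense in $\mathcal{C}^\infty(\Sph^n,Y)$ for all $n$ and $Y$ (\cite{BK22}, Conjecture I). This is known for $n=1$ \cite{BW}, for Grassmannians \cite{BK87}, for $Y=\Sph^n$, and in some further cases \cite{BK22}; see also \cite{Ba1}. In \cite{Ba2} the problem is described as open even when $Y$ is a sphere. Our main result is the following.

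\begin{theorem}\label{main}
Let $Y$ be a homogeneous space with nonzero Euler characteristic. Then for every $n\geq 1$ the regular maps are dense in $\mathcal{C}^\infty(\Sph^n,Y)$.
\end{theorem}

The theorem covers every quotient of a compact Lie group by a closed subgroup of maximal rank. Among these are all compact symmetric spaces of inner type, and so ten of the twelve exceptional ones that are not groups. No rationality assumption is made on $Y$.

A \textit{real flag manifold} is the real locus of $H/P$, where $H$ is a connected reductive $\R$-group and $P$ is a parabolic $\R$-subgroup. All spheres of positive dimension are examples. For these targets we can allow more sources.

\begin{theorem}\label{second}
Let $X$ be one of $\Sph^n$, $\R P^n$, $\C P^n$, $\mathbf{H}P^n$, $\mathbf{O}P^2$, and let $Y$ be a real flag manifold. Then the regular maps are dense in $\mathcal{C}^\infty(X,Y)$.
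\end{theorem}

The projective spaces are regarded as varieties of Hermitian projectors of rank one. Apart from flag manifolds, we do not settle the conjecture for targets with Euler characteristic zero.

Both theorems rest on a criterion in Landweber's Real cobordism $MR$. Banecki \cite{Ba2} introduced Real-oriented cohomology theories into this subject as a source of obstructions. We use $MR$ to construct maps. Let $\sigma$ be the sign representation of $\mathbf{Z}/2$, let $\rho=1+\sigma$, and put $h^j(S)=MR^{j\rho}(S)$ for a space $S$ with involution. Let $\Omega^*$ be algebraic cobordism \cite{LM}.\vspace*{2mm}\\
\textbf{Definition} Let $X=\cX(\R)$ be compact, where $\cX$ is a smooth affine $\R$-scheme, and let $V$ be a smooth projective $\R$-scheme. A class in $h^*(X\times V(\C))$ is \textit{algebraic} if it comes from $\Omega^*(\cX\times V)$. For a continuous map $s:X\to V(\R)$, we denote by $[s]\in h^{\dim V}(X\times V(\C))$ the pullback of the diagonal class under $s\times\mathrm{id}$.

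\begin{theorem}\label{crit}
If $X$ is connected, $V$ is rational over $\R$ and $[s]$ is algebraic, then $s$ is a uniform limit of regular maps.
\end{theorem}

Section \ref{prel} shows that $[s]$ is algebraic for the sources of Theorem \ref{second} and a large class of targets, which we call tame. Theorem \ref{crit} is proved in Section \ref{seccrit}. In Section \ref{secmain} we deduce Theorem \ref{second}, and we prove Theorem \ref{main} by lifting the given map to an auxiliary tame rational variety built from a loop group.

\section{Preliminaries}\label{prel}

In this section a \textit{scheme} is a smooth quasi-projective $\R$-scheme. A complex variety is regarded as a scheme through $\Spec\C\to\Spec\R$. Weil restriction from $\C$ to $\R$ is denoted by $\mathrm{Res}$.

Vector bundles with conjugation have Thom classes in $h^*$, and $V\mapsto h^*(V(\C))$ is an oriented cohomology theory on schemes. It therefore receives a natural map from $\Omega^*$, compatible with pullbacks and projective pushforwards. Let $\LL=\Omega^*(\Spec\R)=MU_*$. We use two facts from \cite{LM}: restriction of $\Omega^*$ to an open subscheme is surjective, and $\Omega^*\otimes_{\LL}\mathbf{Z}=\CH^*$. By the first, algebraic classes do not depend on the choice of $\cX$ and are preserved by pullback along regular maps. They are also preserved by correspondences in $\Omega^*(V\times V')$.

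For $n\in\mathbf{Z}$ put $H_n(S)=\bigoplus_j MR^{j\rho-n}(S)$, and write $H_n(V)=H_n(V(\C))$. The inclusion $S^0\subset S^\sigma$ defines $a\in H_1(\mathrm{pt})$. There is an exact sequence
\begin{equation}\label{ares}
H_{n-1}(S)\xrightarrow{\ a\ }H_n(S)\xrightarrow{\ \mathrm{res}\ }MU^*(S),
\end{equation}
where $\mathrm{res}$ forgets the involution. The next result is due to Hu and Kriz \cite{HK}; see also \cite{GM}, Proposition A.4.

\begin{theorem}\label{hk}
After localization at $2$, the $\LL$-module $\bigoplus_n H_n(\mathrm{pt})$ is generated by the powers of $a$ and by elements
$$a^i v_{l,j}\in H_{2^{l+2}j+i}(\mathrm{pt}),\qquad l\geq0,\quad j\in\mathbf{Z},\quad 0\leq i\leq 2^{l+1}-2.$$
Here $a^{2^{l+1}-1}v_{l,j}=0$, and $\res v_{l,j}$ is the usual generator $v_l$, with $v_0=2$.
\end{theorem}

Let $Q_k$ be the projective quadric $x_0^2+\dots+x_{2^k}^2=0$. It has dimension $2^k-1$, and $Q_0=\Spec\C$. Put $\cQ=\{Q_0,Q_1,\dots,Q_\infty\}$, where $Q_\infty=\Spec\R$. The following notion is a variant of the Chow--K\"unneth property (cf.\ \cite{To}).\vspace*{2mm}\\
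\textbf{Definition} A scheme $V$ is \textit{tame} if, for every projective scheme $P$, the group $\CH(V\times P)$ is generated by composites $\beta\circ\alpha$ with $\alpha\in\CH(V\times Q)$, $\beta\in\CH(Q\times P)$ and $Q\in\cQ$.\vspace*{2mm}

The members of $\cQ$ are tame. By the graded Nakayama lemma, if $V$ is tame then $\Omega^*(V\times P)$ is also generated by composites through the same $Q$'s. An \textit{affine fibration} is a smooth morphism all of whose scheme-theoretic fibres are affine spaces.

\begin{lemma}\label{tame}
(a) An open subscheme of a tame scheme is tame. If $Z\subset V$ is smooth and closed, and $Z$ and $V\setminus Z$ are tame, then $V$ is tame.\\
(b) If $E\to B$ is an affine fibration, then $E$ is tame if and only if $B$ is.\\
(c) If $\pi:E\to B$ is projective and has a rational section, and $E$ is tame, then $B$ is tame.\\
(d) Let $B$ be irreducible, and let $E\to B$ and $E'\to B$ be smooth projective morphisms with isomorphic generic fibres. If $E'$ is tame, so is $E$.
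\end{lemma}
\proof Part (a) follows from the localization sequence, and (b) from homotopy invariance (\cite{EKM}, \S52). For (c), let $\Gamma$ be the closure of the section. Then $z=\pi_*(\Gamma\cdot\pi^*z)$ for all $z\in\CH(B\times P)$, and $\pi_*$ preserves composites.

For (d), let $\Gamma\subset E'\times_B E$ be the closure of the graph of the generic isomorphism. By specialization (\cite{Fu}, 20.3), $\Gamma$ and its transpose restrict to mutually inverse correspondences over every point of $B$. The relative correspondence $\Gamma$ acts on cycles lying over any closed subset of $B$, compatibly with localization. By Noetherian induction on that subset, $\Gamma_*:\CH(E'\times P)\to\CH(E\times P)$ is surjective. It preserves composites.\qed

The \textit{level} $s(E)$ of a field $E$ is the least number of squares with sum $-1$. It is a power of $2$ or $\infty$. One has $Q_k(E)\neq\emptyset$ if and only if $s(E)\leq 2^k$, and then the sum of $2^{k+1}$ squares is hyperbolic over $E$.

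\begin{lemma}\label{level}
Let $K$ be a compact simple adjoint group. There are $k\geq1$ and an element $\epsilon\in K(\R)$ of order $2$ such that, for every field $E\supset\R$:\\
(a) if $K$ is isotropic over $E$, then $s(E)\leq 2^k$;\\
(b) if $s(E)\leq2^k$, then the class of $\epsilon$ in $H^1(\R,K)$ becomes trivial over $E$.
\end{lemma}
\proof Suppose that $K$ is the adjoint group of $SO(m)$, $U(m)$ or $Sp(m)$, with $m\geq2$. Put $\delta=1,2,4$ respectively, and define $k$ by $2^k<\delta m\leq2^{k+1}$. Let $\epsilon$ change the signs of $2^k/\delta$ coordinates. If $K$ is isotropic over $E$, so is the sum of $\delta m$ squares, which gives (a). If $s(E)\leq 2^k$, the sum of $2^k$ squares is isometric to its negative. Hermitian forms are determined by their underlying quadratic forms, so (b) follows.

For $G_2$ take $k=2$ and any $\epsilon$. The group is isotropic exactly when it is split, which happens exactly when the sum of $8$ squares is isotropic.

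For $F_4\subset E_6\subset E_7\subset E_8$ take $k=4$, and let $\epsilon$ be the image of the central involution of $\mathrm{Spin}(9)\subset F_4$. For (b) we must show that $-1$ is a spinor norm of the sum $q$ of $9$ squares. This is clear if $q$ is isotropic. If $s(E)\leq16$, then $q$ and $-q$ both embed in the sum of $16$ squares. The two subspaces intersect, so $q(x)=-q(y)$ for some nonzero $x,y$. This settles the anisotropic case.

It suffices to prove (a) for $E_8$. The compact form has trivial Rost invariant, and it can split over $E$ only if $s(E)\leq16$ (Semenov \cite{Se}). If it is isotropic, its cocycle comes from the derived group of a maximal Levi subgroup of the split $E_8$. That derived group is a product of groups $SL_m$ and at most one split factor of type $D_5$, $D_7$, $E_6$ or $E_7$, embedded with Dynkin index $1$. For these factors the Rost invariant has trivial kernel \cite{Ga}. So the group splits over $E$.\qed

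\begin{lemma}\label{flag}
Let $\cF$ be a projective homogeneous variety under a connected reductive $\R$-group, possibly without real points. Then $\cF\times Q$ is tame for every $Q\in\cQ$.
\end{lemma}
\proof We use induction on $\dim\cF$, the case of a point being clear. We may assume that the group is adjoint and acts faithfully.

If the group is isotropic, the Bia\l ynicki-Birula decomposition stratifies $\cF$ by affine fibrations over real or complex projective homogeneous varieties of smaller dimension \cite{Br}. A complex one, multiplied by $Q$, is stratified by complex affine spaces. So Lemma \ref{tame} and induction apply.

If the group is compact, choose a simple factor and take $k,\epsilon$ from Lemma \ref{level}. Twisting $\cF$ by $\epsilon$ gives a variety $\cF'$ with a faithful action of an isotropic group, to which the previous case applies. Let $Q=Q_l$. If $l\leq k$, then $\cF$ and $\cF'$ are isomorphic over $\R(Q)$, and we use Lemma \ref{tame}(d).

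Let $l>k$. Over $\R(Q_k)$, the variety $\cF\times Q$ is isomorphic to $\cF'\times Q^{s}$, where $Q^s$ is a split quadric or a point. Hence $\cF\times Q\times Q_k$ is tame. The chosen factor is isotropic over $\R(\cF)$, so $Q_k$ has a point over this field. Lemma \ref{tame}(c) completes the proof.\qed

\begin{lemma}\label{orbit}
Let $K$ be a compact connected group. Let $O$ be a scheme with a $K$-action such that $O_\C\cong K_\C/(T\ltimes U)$, where $T$ is a maximal torus of $K_\C$ and $U$ is unipotent. Then $O$ and $O_\C$ are tame.
\end{lemma}
\proof Let $O'$ parametrize a point of $O$ together with a maximal torus of its stabilizer. Then $O'\to O$ is an affine fibration, and $O'_\C\cong K_\C/T$. The latter is an affine fibration over the complex flag variety, so $O_\C$ is tame.

The real structure of $O'$ induces an involution $\theta$ of the cocharacter lattice of $T$ which permutes the roots. Choose a generic $\theta$-fixed cocharacter $\nu$. Its parabolic subgroup $P$ defines an $\R$-morphism from $O'$ to a form $\cF$ of $K_\C/P$. By genericity, $\theta\alpha=-\alpha$ for every root $\alpha$ orthogonal to $\nu$.

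Choose a Borel subgroup $B$ with $T\subset B\subset P$. Let $E\to\cF$ be the Weil restriction of $K_\C/B\to\cF_\C$ along $\cF_\C\to\cF$. The pair $(B,\theta B)$ defines an equivariant morphism $O'\to E$. These two Borel subgroups are opposite modulo the unipotent radical of $P$. So the morphism is an affine fibration onto an open subscheme of $E$.

The generic fibre of $E\to\cF$ is that of $\cF\times\Res(P/B)\to\cF$. This product is stratified by schemes $\cF\times\A^m$ and $\cF\times Q_0\times\A^m$. By Lemmas \ref{flag} and \ref{tame}, the schemes $E$, $O'$ and $O$ are tame.\qed

The next result is where the source enters. Its case $n=0$ is related to the computation of Vishik and Yagita \cite{VY}.

\begin{proposition}\label{sphere}
For all $n\geq0$ and $Q\in\cQ$, every class in $h^*(\Sph^n\times Q(\C))$ is algebraic.
\end{proposition}
\proof This group is $H_0(Q)\oplus H_n(Q)$, where $H_n(Q)$ consists of the classes vanishing at a base point of $\Sph^n$. We show that all elements of $H_n(Q)$ are algebraic.

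\step{Step 1. Two operations.} Pushforward along the equator $\Sph^{n-1}\subset\Sph^n$ multiplies by the restriction to $\R$ of the Thom class of $\C$, that is, by $a$. Hence multiplication by $a$ preserves algebraic classes.

Next let $T$ be a projective scheme, and let $\Lambda\subset\cO_T^N$ be a subbundle of rank $N/2$ on which the sum of squares vanishes. Inside
$$\{(x,x',t)\in\A^{n+1}\times\A^N\times T:\ \textstyle\sum x_i^2+\sum x_i'^2=1\}$$
the condition $x'\in\Lambda_t$ defines a vector bundle over $\{\sum x_i^2=1\}\times T$. Pull a class back to this bundle and push it forward. The map $\R^N\to\C^N/\Lambda_t$ is an isomorphism of real vector spaces. So on real spheres this operation is the Thom isomorphism $H_n(T)\to H_{n+N}(T)$ of $\cO^N/\Lambda$. It is multiplication by an invertible class $\beta_\Lambda\in H_N(T)$, and it preserves algebraic classes.

\step{Step 2. Reduction to the prime $2$.} We have $H_0(Q_0)=\LL$ and $H_1(Q_0)=0$. Step 1 with $N=2$ therefore proves the proposition for $Q_0$. The complex variety $Q_\C$ is stratified by affine spaces, so its diagonal is a sum of composites through $Q_0$. Thus all of $H_n(Q_\C)$ is algebraic. Pulling back to $Q_\C$ and pushing forward shows that $2H_n(Q)$ is algebraic. From now on we localize at $2$.

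\step{Step 3. Generators.} The sum of $2^{l+1}$ squares is hyperbolic over $\R(Q_l)$. So there is a birational morphism $\pi:T_l\to Q_l$ of projective schemes with a subbundle $\Lambda_l\subset\cO_{T_l}^{2^{l+1}}$ as in Step 1. For $j\geq0$, the sum of $2j$ copies of $\Lambda_l$ gives an algebraic class $\beta_{l,j}\in H_{2^{l+2}j}(T_l)$. Put
$$w_{l,j}=\res\!\int_{T_l}\beta_{l,j}\in\LL .$$
We have $w_{0,j}=\pm2$. For $l\geq1$, the class $\pm w_{l,j}$ is represented by $T_l(\C)$, with its stable normal bundle increased by $2j$ copies of $\cO^{2^{l+1}}/\Lambda_l$. Since $T_l$ has no real points, its zero-cycles have even degree. Hence all Chern numbers of $w_{l,j}$ are even, and its additive Chern number $s_d$, where $d=2^l-1$, satisfies
$$s_d(w_{l,j})\equiv s_d(T_l)\equiv s_d(Q_l)=2(d+2-2^d)\equiv2\pmod 4.$$
The middle congruence is Rost's degree formula (\cite{LM}, \S4.4). These properties characterize $v_l$, up to a unit, modulo $(v_0,\dots,v_{l-1})$. Thus for any $j_0,\dots,j_l\geq 0$,
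\begin{equation}\label{ideal}
(w_{0,j_0},\dots,w_{l,j_l})=(v_0,\dots,v_l).
\end{equation}

\step{Step 4. The point.} By Theorem \ref{hk}, $H_0(\mathrm{pt})=\LL$. For $n>0$, the image $\res H_n(\mathrm{pt})$ lies in the ideal generated by those $v_l$ for which $2^{l+2}$ divides $n$. By (\ref{ideal}), this ideal is the restriction of algebraic classes. Now (\ref{ares}), Step 1 and induction on $n$ give the assertion.

\step{Step 5. The quadric $Q=Q_k$, $k\geq1$.} We use induction on $k$. Put $d=2^k-1$ and $N=2^{k+1}$. We shall use the fact that a map between spectra $F(S_+,MR)$, for free spaces $S$, is an equivalence if it is one nonequivariantly.

The class $\pi_*\beta_{\Lambda_k}\in H_N(Q)$ has underlying leading term $\pm1$, so it is invertible. By the projection formula, multiplication by it preserves algebraic classes. So we may assume $0\leq n<N$, and we use induction on $n$.

Let $Q'\subset Q$ be the subquadric in $2^k-1$ variables. By Rost's decomposition (see \cite{KM}, \S7), the motive of $Q'$ is a sum of twists of summands of the motives of $Q_l$ with $l<k$. Hence all of $H_n(Q')$ is algebraic. The same decomposition gives $e\in\Omega^*(Q'\times Q)$, of dimension $\dim Q'+1$, which maps the singular cohomology of $Q'(\C)$ isomorphically onto $\bigoplus_{0<i<d}H^{2i}(Q(\C))$. The pushforward $\zeta$ of $e$ to $Q'$ vanishes in $\CH(Q')$ for reasons of dimension. Subtract from $e$ the image of $\zeta$ under the diagonal map $Q'\to Q'\times Q$. This does not change the action on singular cohomology, and now $\int_Q e_*=0$.

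Let $S$ be the sphere of dimension $2d$ with the antipodal involution. There is an equivariant map $c:Q(\C)\to S$. The quotient of $Q(\C)$ by conjugation is the Grassmannian of planes in $\R^{d+2}$. The degree of $c$ modulo $2$ is the value of $w_1^{2d}$ on it, for the tautological bundle. This is the $d$-th Catalan number, which is odd since $d=2^k-1$. It follows that
\begin{equation}\label{split}
(c^*,e_*):H_n(S)\oplus H_n(Q')\longrightarrow H_n(Q)
\end{equation}
is an isomorphism. It remains to show that $c^*H_n(S)$ is algebraic.

The cofibration $S_+\to S^0\to S^{(N-1)\sigma}$ gives an exact sequence
$$H_n(\mathrm{pt})\longrightarrow H_n(S)\xrightarrow{\ \partial\ }H_{n-N}(\mathrm{pt})\xrightarrow{a^{N-1}}H_{n-1}(\mathrm{pt}).$$
Nonequivariantly, $\partial$ takes the coefficient of the top cell. By Theorem \ref{hk}, only generators with $l<k$ occur in degrees $-N,\dots,-1$. They are killed by $a^{N-1}$, so $\partial$ is surjective. The same theorem gives $H_{-N-1}(\mathrm{pt})=0$.

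Let $l<k$ and $n=2^{l+2}j$. Push $\beta_{l,j}$ forward along $T_l\to Q_l\subset Q$, and write the result as $c^*\eta_l+e_*\eta_l'$ by (\ref{split}). Then $c^*\eta_l$ is algebraic. The class $\res\eta_l$ has positive degree, so it is a multiple of the top class of $S$. Integration over $Q$ gives $\deg(c)\,\res\partial\eta_l=\pm w_{l,j}$.

Now let $\xi\in H_n(S)$. By Theorem \ref{hk} and (\ref{ideal}), we can subtract an $\LL$-linear combination of the $\eta_l$ so that $\res\partial\xi=0$. Then $\partial\xi=az$ with $z\in H_{n-N-1}(\mathrm{pt})$. If $n=0$, then $z=0$ and $\xi$ comes from the point. If $n>0$, then $z=\partial\xi'$ with $\xi'\in H_{n-1}(S)$, and $\xi-a\xi'$ comes from the point. Steps 1 and 4 and induction complete the proof.\qed

\begin{corollary}\label{alg}
Let $X$ be one of the varieties of Theorem \ref{second}. Let $J$ be a tame open subscheme of a projective scheme $V$. Then $[s]$ is algebraic for every continuous map $s:X\to J(\R)$.
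\end{corollary}
\proof The graph of the inclusion $J\subset V$ is a sum of composites $\beta\circ\alpha$ in $\Omega^*(J\times V)$. So $[s]$ is the sum of the classes $\beta\circ(s\times\mathrm{id})^*\alpha$. It is therefore enough to know that all classes in $h^*(X\times Q(\C))$ are algebraic, for $Q\in\cQ$. For spheres this is Proposition \ref{sphere}.

Let $X$ be a projective space, consisting of projectors $p=(p_{ij})$, and let $X'=\{p_{00}=0\}$. By induction on the dimension, all classes over $X'$ are algebraic. Deleting the $0$-th row and column and dividing by $1-p_{00}$ gives a rational retraction $X\dashrightarrow X'$, regular along $X'$. Hence every class over $X'$ extends to an algebraic class over $X$. The $0$-th row of $p$ defines a regular map onto the sphere $p_{00}^2+\sum_{j>0}|p_{0j}|^2=p_{00}$, which identifies this sphere with $X/X'$. So the classes vanishing over $X'$ are algebraic too.\qed

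\section{Proof of Theorem \ref{crit}}\label{seccrit}

Put $n=\dim X$ and $d=\dim V$, and assume $n\geq 1$. We shall approximate $s$ by a Nash map whose poles, in an affine chart of $V$, are algebraic, and then reproduce these poles by rational functions. The cycles used below are modelled on Voevodsky's framed correspondences (cf.\ \cite{EHKSY}).

\begin{lemma}\label{moving}
The group $\Omega^d(\cX\times V)$ is generated by classes $[Z\to\cX\times V]$ with $Z$ smooth and finite over $\cX$.
\end{lemma}
\proof Let $\overline\cX$ be a smooth projective compactification of $\cX$. By a theorem of Koll\'ar and Voisin \cite{KV}, $\CH(\overline\cX\times V)$ is generated by classes $\pi_*(c_1(L_1)\cdots c_1(L_q))$, where $\pi:P\to\overline\cX\times V$ is flat, $P$ is smooth and projective, and the $L_i$ are line bundles. In $\Omega^*$ such classes span an $\LL$-submodule, since $P$ can be multiplied by any smooth projective scheme. By the graded Nakayama lemma they span everything. For classes of dimension $n$, the fibres of $P\to\overline\cX$ have dimension $q$.

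Let $H$ be very ample on $P$. By the formal group law, $\prod_i c_1(L_i\otimes H^m)$ is a finite sum $\sum_j\binom{m}{j}z_j$ with $z_j\in\Omega^*(P)$. So its value at $m=0$ is an integral combination of its values at large $m$. For large $m$, the sections of $L_i\otimes H^m$ which vanish on a given positive-dimensional subvariety have codimension greater than $n$. Hence general sections cut out a smooth subscheme which is finite over $\overline\cX$.\qed

Let $J$ be a smooth irreducible affine $\R$-scheme of dimension $r$. Let $h\in\cO(J)$ be a nonzero nonunit, and let $D$ be the subscheme $h=0$. We write $\pi_c^{*}$ for equivariant stable cohomotopy with compact supports. The equivariant homotopy theory used here can be found in \cite{May}.\vspace*{2mm}\\
\textbf{Definition} A \textit{framed cycle} is a closed subscheme $N\subset\cX\times D$, finite over $\cX$, together with $r$ generators of its conormal module in $\cX\times D$.\vspace*{2mm}

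Lifts of these generators define, by the Pontryagin--Thom collapse, a class $\langle N\rangle\in\pi_c^{r\rho}(X\times D(\C))$. Likewise, the graph of a Nash map $s:X\to J(\R)$, with a Nash trivialization of $s^*TJ$, defines a class on $X\times J(\C)$. We denote its restriction to $X\times D(\C)$ by $\langle s\rangle$. Replacing $J$ by $J\times\A^1$, with one more equation, changes neither the group nor these classes.

\begin{lemma}\label{key}
Suppose that $\langle s\rangle=\sum\pm\langle N_j\rangle$ for framed cycles $N_j$. After replacing $J$ by some $J\times\A^m$, there is $F\in\cO(\cX\times J)^r$ whose zero scheme $Z$ has the following properties.\\
(a) $Z$ contains the graph of a Nash map $s':X\to J(\R)$, as close to $s$ as we wish, and is \'etale over $\cX$ along this graph.\\
(b) $Z\cap(\cX\times D)$ is finite over $\cX$ and is a disjoint union $M\sqcup N$ of closed subschemes. All complex points of $M$ over $X$ lie on the graph of $s'$, and $N$ does not meet this graph.
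\end{lemma}
\proof Choose a finite morphism $(z_1,\dots,z_{r-1}):D\to\A^{r-1}$, and lift the $z_i$ to $J$. Every function on $D$ is integral over $\R[z]$, so it has polynomial growth in $z$ for every valuation. Consider equations
\begin{equation}\label{monic}
F_i=G_i+\varepsilon_i\,p_i(z_i)^{m_i},\qquad i<r,
\end{equation}
where $p_i$ is monic of positive degree, $\varepsilon_i\in\R\setminus\{0\}$, and $m_i$ exceeds the order of growth of $G_i$. On their zero set the largest $z_i$ must stay bounded. More precisely, $F_1=\dots=F_i=0$ defines a subscheme of $\cX\times D$ which is finite over $\cX\times\A^{r-1-i}$. If the coefficients are only continuous functions on $X$, the same holds in each fibre, with uniform bounds.

\step{Step 1. Removing the signs.} Given a framed cycle $N_j$, lift its generators to functions $F_1,\dots,F_r$. Since $N_j$ is finite over $\cX$, its ideal contains a monic polynomial in each $z_i$. So we can take $F_1,\dots,F_{r-1}$ of the form (\ref{monic}). The zero scheme of $F$ is then $N_j\sqcup N_j'$ for a framed cycle $N_j'$. Deforming $F_r$ to $1$ shows that $\langle N_j\rangle+\langle N_j'\rangle=0$.

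We may therefore assume $\langle s\rangle+\sum\langle N_j\rangle=0$. Add a coordinate $t$ to $J$, and place the graph of $s$ at $t=0$ and $N_j$ at $t=j\geq1$. Then $\langle s\rangle+\langle N\rangle=0$ for one framed cycle $N$. Add further coordinates so that $r\geq n+4$, and choose the $z_i$ anew.

Let $\mathcal A$ be the tensor product of $\cO(J)$ with the ring of Nash functions on $X$. The ideals $I_s,I_N\subset\mathcal A$ of the graph and of $N$ are comaximal. Put $I=I_sI_N$, and choose $F^0\in\mathcal A^r$ inducing both framings. Let $g=(g_1,\dots,g_p)$ generate $I^2$, and let $\Gamma$ be the zero set of $I$ in $X\times D(\C)$. This set is compact and has finite fibres over $X$.

Call a map $F:X\times D(\C)\to\C^r$ \textit{admissible} if
\begin{itemize}
\item $F=F^0+\sum_l a_lg_l$, where the maps $a_l$ are continuous, semialgebraic and equivariant;
\item $F^{-1}(0)=\Gamma$, and $F_r^{-1}(0)$ is compact.
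\end{itemize}
Near $\Gamma$, the components of $F^0$ generate $I$ modulo $h$. So on every compact set an admissible map satisfies
\begin{equation}\label{loj}
|F|\geq c\,|g|\quad\text{for some }c>0.
\end{equation}

\step{Step 2. An admissible map exists.} Let $S$ be the one-point compactification of $X\times D(\C)$, triangulated equivariantly and semialgebraically. Let $T$ be a small regular neighbourhood of $\Gamma$, and let $S'$ be the closure of $S\setminus T$. Define
$$\varphi:\partial T\sqcup\{\infty\}\longrightarrow\C^r\setminus\{0\}\simeq S^{r\rho-1}$$
by $F^0$ on $\partial T$ and by $\varphi(\infty)=(0,\dots,0,1)$. The stable obstruction to extending $\varphi$ over $S'$ lies in $\pi^{r\rho}(S/(T\sqcup\{\infty\}))$. Its image in $\pi^{r\rho}(S)$ is $\pm(\langle s\rangle+\langle N\rangle)=0$. The kernel of this map is a quotient of $\pi^{r\rho-1}(\Gamma_+)$, which vanishes because $\dim\Gamma\leq n<r-1$. So $\varphi$ extends stably.

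The space $S$ has dimension $n+2r-2$, and its fixed set has dimension at most $n+r-1$. As $r\geq n+4$, we are in the range of the equivariant Freudenthal theorem, and $\varphi$ itself extends. Take the extension to be semialgebraic and constant near $\infty$. Together with $F^0|_T$ it gives an admissible map, with $a_l=(F-F^0)\bar g_l/|g|^2$.

\step{Step 3. Making the components polynomial, one at a time.} Suppose that $F$ is admissible, and that $F_1,\dots,F_{i-1}$ have the form (\ref{monic}) with $F_j\in F_j^0+I^2$. Put
$$\Sigma=\{F_j=0\text{ for all }j\neq i\}\subset X\times D(\C).$$
This set is compact. We first arrange that its fibres over $X$ are finite. For $i=r$ they already are.

Let $i<r$. Add to $(F_{i+1},\dots,F_r)$ the term $\chi\sum_l P_lg_l$. Here $\chi$ is an invariant semialgebraic cutoff function equal to $1$ near $F_r^{-1}(0)$, and the $P_l$ are small equivariant polynomial maps, of a fixed large degree, in the real coordinates of $D(\C)$. By (\ref{loj}) the map stays admissible, and $\Sigma\subset\{\chi=1\}$. These perturbations take arbitrary values, subject to equivariance, at any $n+1$ distinct, pairwise nonconjugate points of a fibre of $\{\chi=1\}\setminus\Gamma$.

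Let $R$ be the nonreal part, or the real part, of $\{F_1=\dots=F_{i-1}=0,\ \chi=1\}\setminus\Gamma$. Put $e=2(r-i)$ in the first case and $e=r-i$ in the second. The fibres $R_x$ have dimension at most $e$, and $\Sigma$ is cut out of $R$ by $e$ real equations.

If $\Sigma\cap R_x$ is infinite, it contains an arc on which some real coordinate $y$ is strictly monotone. Only finitely many slices $R_x\cap\{y=c\}$ can have dimension $e$. So there are rational numbers $c_0,\dots,c_n$ whose slices have dimension less than $e$ and contain distinct, pairwise nonconjugate points of $\Sigma$. For fixed $y,c_0,\dots,c_n$, the point $x$ and these $n+1$ points depend on at most $n+(n+1)(e-1)$ parameters. They impose $(n+1)e$ independent conditions on the $P_l$, which is more. Thus the bad perturbations form a countable union of null sets. We choose a good one.

Every equivariant continuous function on $\Sigma$ is now a uniform limit of elements of $\cO(\cX\times J)$. Indeed, one interpolates on each fibre, patches with a partition of unity on $X$, and applies the Weierstrass theorem. Replace the $i$-th components of the $a_l$ by close approximations of this kind. On $\Sigma$ we had $|F_i|=|F|\geq c|g|$. So the new $F_i$ vanishes on $\Sigma$ only at $\Gamma$, and $F^{-1}(0)$ is unchanged.

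If $i<r$, we also add $\varepsilon_ip_i(z_i)^{m_i}$ to $F_i$, where $p_i=(z_i-z_i\circ s)^2q_i(z_i)^2\in I^2$ and $q_i$ is a monic polynomial over $\cO(\cX)$ vanishing on $N$. We choose $m_i$ large and then $\varepsilon_i$ small. Then $F$ remains admissible, and the induction continues.

\step{Step 4. Making the coefficients polynomial.} We have obtained $F\in F^0+(I^2)^r$, with zero set $\Gamma$ on $X\times D(\C)$ and with $F_1,\dots,F_{r-1}$ of the form (\ref{monic}). It is the sum of an algebraic lift of the framing of $N$ and a combination, with Nash coefficients, of algebraic functions in the square of the ideal of $N$. Approximate these coefficients by elements of $\cO(\cX)$, keeping the form (\ref{monic}).

The implicit function theorem gives (a), and shows that the graph of $s'$ is the whole zero set in a fixed neighbourhood of the graph of $s$ in $X\times J(\C)$. The scheme $Z\cap(\cX\times D)$ is finite over $\cX$. Since $F$ generates the conormal module of $N$, this scheme is $M\sqcup N$ for some $M$. Its points over $X$ are uniformly bounded, so they lie close to $\Gamma$. In a fixed neighbourhood of $N$ there are no zeros other than $N$, because the perturbation is of second order there. This gives (b).\qed

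\noindent\textit{Proof of Theorem \ref{crit}.} Identify a dense affine open subset $U\subset V$ with an open subset of $\A^d$. We may assume that $s$ is Nash and that $s(X)$ meets $U$. By Lemma \ref{moving}, $[s]=\sum\pm[Z_j]$ with $Z_j$ smooth and finite over $\cX$.

We first turn this equality into a framed one. Let $\gamma$ be the tautological bundle on the Grassmannian $\mathrm{Gr}=\mathrm{Gr}(a,b)$. By Atiyah duality and the definition of $MR$, the group $h^d(X\times V(\C))$ is the colimit over $a,b$ of the groups of stable equivariant maps
\begin{equation}\label{stage}
[X_+,\ V(\C)_+\wedge\Sigma^{-a\rho}\mathrm{Th}(\gamma)].
\end{equation}
Embed $Z_j$ in $\cX\times\A^a$ and classify its normal bundle by a morphism $Z_j\to\mathrm{Gr}$. The Pontryagin--Thom construction represents $[Z_j]$ in (\ref{stage}). The class $[s]$ is represented in the same way, with a constant map to $\mathrm{Gr}$. Take $a,b$ so large that our equality holds in (\ref{stage}).

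By Jouanolou's trick there is an affine scheme $J_0$ which is a torsor under a vector bundle over $V\times\mathrm{Gr}$. Let $J_1$ be the total space of a vector bundle over $J_0$, chosen so that $TJ_1\oplus\gamma$ is trivial. Put $J=J_1\times\A^a$ and $r=\dim J$. Atiyah duality identifies (\ref{stage}) with $\pi_c^{r\rho}(X\times J(\C))$.

Since $Z_j$ is affine, its map to $V\times\mathrm{Gr}$ lifts to $J_1$. This embeds $Z_j$ in $\cX\times J$ with normal bundle $TJ_1\oplus\gamma$, which is trivial. Likewise $s$ lifts to a framed Nash map $\tilde s:X\to J(\R)$. Under the identification, our classes become the Pontryagin--Thom classes of these framed submanifolds.

Let $\psi:J\to V$ be the projection. Choose a nonunit $h\in\cO(J)$ which vanishes outside $\psi^{-1}(U)$ and does not vanish identically on $\tilde s(X)$. Intersecting with $D=\{h=0\}$, we obtain the hypothesis of Lemma \ref{key} for $\tilde s$. Let $Z,s',M$ be given by that lemma.

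Let $A$ be the ring of regular functions on $X$. Let $B$ be the localization of $\cO(Z)$ at the functions with no zero on the graph of $s'$. The maximal ideals of both rings correspond to the points of $X$, and $A\to B$ is faithfully flat and unramified. Both rings are domains, since $X$ is connected, and $h\neq0$ in $B$.

By Lemma \ref{key}(b), $B/hB=\cO(M)\otimes_{\cO(\cX)} A$ is finite over $A$. Its fibre at each point of $X$ is $\R$ or $0$. By Nakayama's lemma $B/hB=A/\mathfrak a$ for an ideal $\mathfrak a$, and comparison of the completed local rings gives $\mathfrak aB=hB$. So $\mathfrak a$ is invertible and
\begin{equation}\label{polar}
\mathfrak a^{-e}/\mathfrak a^{k}\cong h^{-e}B/h^kB\qquad\text{for all }e,k\geq0.
\end{equation}

On $\{h\neq0\}$, the map $\psi$ is given by some $v\in\cO(J)[1/h]^d$. We claim that for large $k$ the rational map
$$\Psi:J\times\A^d\dashrightarrow V,\qquad \Psi(z,\xi)=v(z)+h(z)^k\xi,$$
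is regular along $J\times\{0\}$, where it equals $\psi$. Cover $J$ by finitely many affine open sets $J'$, each mapped into an affine open set $V'\subset V$. Then $U\cap V'=\{q\neq0\}$ for a polynomial $q$ on $\A^d$, and the coordinates of $V'$ have the form $p/q^m$. The function $q(v)$ is a unit of $\cO(J')[1/h]$. Hence for large $k$,
$$\frac{p}{q^m}(v+h^k\xi)=\frac{(p/q^m)(v)+\delta'}{(1+\delta)^m},$$
where $\delta,\delta'\in\cO(J')[\xi]$ vanish at $\xi=0$. This proves the claim.

Regard $v$ as an element of $B[1/h]^d$. By (\ref{polar}) there is $v'\in\mathrm{Frac}(A)^d$ with $v'=v+h^k\xi$ and $\xi\in B^d$. Generators of $\mathfrak a^k$ have the form $h^kb_l$, where the $b_l\in B$ have no common zero on $X$. So we may replace $\xi$ by $\xi+\sum b_lc_l$ for any $c_l\in A^d$. By the Weierstrass theorem we can make $\xi$ uniformly small.

The map $x\mapsto\Psi(s'(x),\xi(x))$ is then defined on all of $X$ and close to $s$. In an affine open subset of $V$ containing $V(\R)$, its coordinates belong to $B$. They also belong to $\mathrm{Frac}(A)$, because the map generically equals $v'$. By faithful flatness they belong to $A$. So the map is regular.\qed

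\section{Proofs of Theorems \ref{main} and \ref{second}}\label{secmain}

\noindent\textit{Proof of Theorem \ref{second}.} The variety $H/P$ is rational over $\R$, since its big cell is an affine space. It is tame by Lemma \ref{flag}. By Corollary \ref{alg} and Theorem \ref{crit}, every continuous map $X\to Y$ is homotopic to a regular map. Now apply Theorem 1.1 of \cite{BK22}.\qed

For Theorem \ref{main} we need algebraic models of principal bundles on spheres.

\begin{lemma}\label{model}
Let $G$ be a connected complex reductive group, and let $E$ be a topological principal $G$-bundle on $\Sph^n$, $n\geq3$. There are a smooth irreducible affine complex variety $W$, an algebraic $G$-torsor $\mathcal P$ on $W$ and a continuous map $\psi:\Sph^n\to W(\C)$ with $\psi^*\mathcal P\cong E$. Moreover, $W$ is stratified by open subsets of affine spaces, on each of which $\mathcal P$ is trivial.
\end{lemma}
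\proof Since $n\geq3$, we may assume that $G$ is semisimple and simply connected. Write
$$\Sph^n=(D^2\times S^{n-2})\cup(S^1\times D^{n-1}).$$
Then $E$ is glued from trivial bundles by a family $\gamma_\theta(u)$ of loops in $G$, where $\theta\in S^{n-2}$, $u\in S^1$ and $\gamma_\theta(1)=1$. We may take the $\gamma_\theta$ to be Laurent polynomials in $u$ of bounded degree (\cite{PS}, \S8.6). They then define a bounded family of $G$-bundles on $\mathbf{P}^1$.

Choose a quasi-compact open substack of the stack of $G$-bundles on $\mathbf P^1$ containing this family. For large $k$, the bundles in this substack, equipped with a trivialization to order $k$ at $u=1$, form a smooth irreducible quasi-projective variety $M_0$ (cf.\ \cite{Va}, Lemma 3.1). By Grothendieck's classification, $M_0$ is a finite union of orbits $G_k/\mathrm{Aut}(\mathcal E_\lambda)$, where $G_k$ is the jet group and $\mathcal E_\lambda$ is the bundle of a cocharacter $\lambda$. Evaluation at $u=1$ maps $\mathrm{Aut}(\mathcal E_\lambda)$ onto a parabolic subgroup $P_\lambda$. Each orbit is thus fibred over $G/P_\lambda$, with fibre a homogeneous space of a unipotent group, and this fibration is trivial over the Schubert cells. Hence $M_0$ is stratified by affine spaces.

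Let $M\to M_0$ be a Jouanolou torsor. Then $M$ is affine, and it is stratified by affine spaces too. Our family defines a continuous map $S^{n-2}\to M_0(\C)$, which lifts to $w:S^{n-2}\to M(\C)$.

The universal bundle on $\mathbf P^1\times M$ is trivial over the open orbit, so it is Zariski locally trivial \cite{CTO}. By \cite{AHW}, Theorem 3.3.7, its restriction to each of the two charts $\A^1\times M$ is pulled back from $M$. It is trivialized at $u=1$, so it is glued from trivial bundles by a morphism $\phi:M\times\mathbf G_m\to G$ with $\phi(\cdot,1)=1$. The charts contract to $u=1$, so the family of based loops $\phi(w(\theta),\cdot)$ is homotopic to $\gamma_\theta$.

Embed $M$ in $\A^N$, with ideal $I$, and let
$$W=\Spec\cO(\A^N)[u,I/u]$$
be the deformation to the normal bundle. Its part $u\neq0$ is $\A^N\times\mathbf G_m$. Its fibre $u=0$ is the normal bundle $\nu$ of $M$, which is stratified by affine spaces. Realize $\nu$ as a complement of $TM$ in the trivial bundle. The formula
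$$\iota(p,y,u)=(p+uy,\,u),\qquad p\in M,\ y\in\nu_p,$$
defines a morphism $\nu\times\A^1\to W$ which is an isomorphism over $u=0$. Its \'etale locus $W'$ contains $\{u=0\}$ and $\{y=0\}$. Glue the trivial torsors on $W'$ and on $\A^N\times\mathbf G_m$ by $\phi(p,u)$. By Nisnevich descent this gives a torsor $\mathcal P$ on $W$. It is trivial on $\{u\neq0\}$ and on $\{u=0\}$.

Finally, extend $w$ to $\tilde w:D^{n-1}\to\C^N$. Put $\psi(u,\theta)=\iota(w(\theta),0,u)$ on $D^2\times S^{n-2}$, and $\psi(u,x)=(\tilde w(x),u)$ on $S^1\times D^{n-1}$. Then $\psi^*\mathcal P$ is glued by $\phi(w(\theta),u)$, so it is isomorphic to $E$.\qed

\noindent\textit{Proof of Theorem \ref{main}.} The case $n=1$ is Theorem A of \cite{BW}. Let $n\geq2$. By Theorem 1.1 of \cite{BK22}, it suffices to show that every continuous map $\Sph^n\to Y$ is homotopic to a regular map.

Choose a point of $Y$ in the relevant component. Choose a maximal compact subgroup of its stabilizer, and a maximal compact subgroup of the acting group containing it. Let $L\subset K$ be their identity components, regarded as $\R$-groups. Up to homotopy equivalence, $K(\R)/L(\R)$ is a finite covering of this component of $Y$. All components of $Y$ are diffeomorphic, so this covering has nonzero Euler characteristic. By the Hopf--Samelson theorem, $L$ contains a maximal torus $T$ of $K$.

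The orbit map induces a rational map $K/L\dashrightarrow Y$. It is regular at the points of $K(\R)/L(\R)$, which form an open subset of $(K/L)(\R)$. So it is enough to approximate any continuous map $f:\Sph^n\to K(\R)/L(\R)$ by regular maps. If $n=2$, then $f$ lifts to $K(\R)/T(\R)$, because $L(\R)/T(\R)$ is simply connected. This is a real flag manifold of the group $\Res K_\C$, and Theorem \ref{second} applies.

Let $n\geq3$ and put $G=L_\C$. Pull back the $L(\R)$-bundle $K(\R)\to K(\R)/L(\R)$ by $f$, and extend its structure group to $G$. Apply Lemma \ref{model} to the resulting bundle, and put
$$J=(\Res\mathcal P\times K)/L,$$
where $L\subset\Res G$ acts diagonally on the right. This is a smooth irreducible affine $\R$-scheme with a morphism to $K/L$. Local lifts of $f$ to $K(\R)$ give local sections of $\psi^*\mathcal P$ with the same $L(\R)$-valued transition functions. Together they define a continuous lift $s:\Sph^n\to J(\R)$ of $f$.

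We claim that $J$ is tame and rational. The stratification of $W$ induces a stratification of $\Res W$ by open subsets of real or complex affine spaces, on which $\Res\mathcal P$ is trivial. So $J$ is stratified by products of such open subsets with
$$E=(\Res G\times K)/L,$$
and the open stratum of $\Res W$ is rational. It is therefore enough to show that $E$ and $E_\C$ are tame and that $E$ is rational.

Let $B\supset T_\C$ be a Borel subgroup of $G$. Then $E$ is a $\Res B$-torsor over
$$E'=(\Res(B\backslash G)\times K)/L.$$
Such a torsor is an affine fibration over an open subset of a vector bundle. It is also generically trivial, with rational fibre. So we may replace $E$ by $E'$.

The $K_\C$-orbits on $E'_\C$ correspond to the $G$-orbits on pairs of Borel subgroups of $G$. They are finite in number. Each stabilizer is an intersection of two Borel subgroups of $G$, hence the semidirect product of a maximal torus of $G$ and a unipotent group. Since $L$ has maximal rank, this torus is maximal in $K_\C$. An orbit defined over $\R$ is tame by Lemma \ref{orbit}. A complex orbit is tame because $K_\C/T_\C$ is an affine fibration both over it and over the complex flag variety. By Lemma \ref{tame}, $E'$ and $E'_\C$ are tame. The open orbit in $E'$ is $K/T$. This is also an open subscheme of the Weil restriction of the flag variety of $K_\C$, so it is rational. The claim follows.

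Let $V$ be a smooth projective compactification of $J$. By Corollary \ref{alg} the class $[s]$ is algebraic. By Theorem \ref{crit}, $s$ is a uniform limit of regular maps $\Sph^n\to V(\R)$. Those close to $s$ take values in $J(\R)$. Their composites with $J\to K/L$ are regular maps approximating $f$.\qed

\end{document}
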